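\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\stab}{\mathrm{stab}}

\title[The smoothable component is not normal]
{The Smoothable Component of the Hilbert Scheme of Points is not Normal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert scheme of points, orbit closures, stabilizers, normality,
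commuting matrices, secant varieties}
\subjclass[2020]{14C05, 14L30, 14N07}

\begin{document}

\begin{abstract}
B\"urgisser and Ikenmeyer~\cite{BI11} proved that the orbit closure of the unit
tensor is not normal. They found a function on the orbit that stays bounded at
the boundary but, for reasons of symmetry, cannot be regular there. We
decide whether the smoothable component of the Hilbert scheme of $m$
points in $\C^n$ is always normal. In this setting their function becomes the
discriminant, which is regular. We detect nonnormality by comparing the
stabilizer of a finite set with that of its initial ideal.

We prove that the smoothable component is not normal for $n\ge16$ and $m\ge24$.
It has points with several branches, and the number of branches can grow
exponentially in~$m$. For $n\ge30$ and $m\ge62$, normality already fails at a
Gorenstein point. It follows that neither the principal component of the
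commuting variety nor the secant varieties of Veronese embeddings of high degree
are normal in general.
\end{abstract}

\maketitle

\section{Introduction}

B\"urgisser and Ikenmeyer~\cite{BI11} treat border rank as a question about the
orbit closure $\Omega_m$ of the $m$th unit tensor, and they describe the
functions on the orbit by means of its stabilizer. The hard part, which they
call the extension problem, is to tell which of these functions are regular on
the closure. In one case they give the answer. The squared determinant descends
from the group to the orbit and extends continuously to $\Omega_m$, but for
$m\ge5$ its weight does not occur in the coordinate ring. Hence $\Omega_m$ is
not normal. Results of the same kind are in~\cite{Kum,BI17}. The aim of this
paper is to prove a nonnormality result for Hilbert schemes.

The closure of the set of reduced subschemes in $\Hilb^m(\C^n)$ is called the
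smoothable, or principal, component. For $n\le2$ it is smooth and is the whole
Hilbert scheme~\cite{Fog}. For $n\ge3$ there are in general other
components~\cite{Iar}, and for large $n$ these have nearly arbitrary
singularities~\cite{Jel20}. Much less is known about the singularities of the
smoothable component itself; see~\cite{Jel23} for a survey of open questions.
Haiman~\cite[\S5.2]{Hai} conjectured that it is Cohen--Macaulay, and
Lee~\cite{Lee} gave a counterexample with nine points in $\C^8$. This does not
decide whether it is normal, and to our knowledge no nonnormal point has been
known.

The closest result we are aware of is due to Craw, Maclagan and
Thomas~\cite{CMT}, who found a finite abelian group $G$ for which the main
component of the $G$-Hilbert scheme is not normal. That variety is a component
of a fixed locus, so nothing follows for the ambient variety. The theorem
of~\cite{BI11} does not answer the question either. An open part of $\Omega_m$
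has the same singularities as the smoothable component, but on structure tensors
of commutative algebras the function used in~\cite{BI11} is the discriminant,
which is regular.

We show that the smoothable component is not normal whenever $n\ge16$ and
$m\ge24$ (Theorem~\ref{th:main}). In fact, it has a point with at least
$2^{r-1}$ branches if $n\ge8r$ and $m\ge12r$, and a Gorenstein point with at
least three branches if $n\ge30$ and $m\ge62$. In \S\ref{se:nonnormal} we draw
consequences for commuting matrices, for $\Omega_m$, and for secant varieties.

The argument resembles the one in~\cite{BI11}: on a normal variety
certain functions must extend, and a symmetry forbids their extension. Here the
symmetry is the stabilizer of a boundary point. Shrink a finite set $\Gamma$ to
the origin and let $J$ be the limit ideal. If $\Gamma$ is rigid in a suitable
sense, then normality at $J$ forces every symmetry of $J$ to come from a
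symmetry of~$\Gamma$ (Theorem~\ref{th:crit}). We then place two rigid sets in
complementary subspaces. Multiplying one of them by a suitable root of unity
changes the union but not its limit. The main work is to show that the union is
again rigid (Theorem~\ref{th:sum}) and to find rigid sets
(\S\ref{se:orbits}, \S\ref{se:ex}).

Degeneration to initial ideals is a standard tool in this subject,
cf.~\cite{Pin,CEVV}, and our limit algebras are variants of the classical
connected sums, cf.~\cite{AAM}. We do not claim that our bounds are optimal, and
the cases $3\le n\le15$ remain open. All computations can be checked by hand.
The longer proofs are collected in \S\ref{se:proofs}.

\section{Preliminaries}

\subsection{The smoothable component}

Let $V$ be a complex vector space of dimension $n$ and $\Oh(V)$ its ring of
polynomial functions. The Hilbert scheme $\Hilb^m(V)$ parametrizes the ideals of
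colength $m$ in $\Oh(V)$, or equivalently the subschemes of length~$m$. The sets
of $m$ distinct points form a smooth irreducible open subset. Its closure, with
the reduced structure, is the {\em smoothable component} $\Sm^m(V)$.

The {\em number of branches} of a variety at a point is the number of preimages
of that point in the normalization. At a normal point it equals one. It is
preserved by smooth morphisms, since normalization commutes with smooth base
change. Smooth morphisms are also open. So the preimage of $\Sm^m(V)$ under a
smooth morphism to $\Hilb^m(V)$ is the closure of the preimage of the reduced
subschemes.

\begin{lemma}\label{le:inherit}
If $\Sm^m(\C^n)$ has a point with $b$ branches, then so has
$\Sm^{m'}(\C^{n'})$ for all $n'\ge n$ and $m'\ge m$. If the first point is a
Gorenstein scheme, then the second can be chosen Gorenstein.
\end{lemma}

\begin{proof}
The subschemes of $V\times\C$ that project isomorphically onto their image in
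$V$ form an open subset of $\Hilb^m(V\times\C)$, which is a vector bundle over
$\Hilb^m(V)$. The map $(Z,p)\mapsto Z\sqcup\{p\}$, defined for $p\notin Z$, is
\'etale from an open subset of $\Hilb^m(V)\times V$ to $\Hilb^{m+1}(V)$. Both
constructions preserve being reduced and being Gorenstein.
\end{proof}

\subsection{Commuting matrices and the unit tensor}

Let $\Com(n,m)$ be the closure of the set of simultaneously diagonalizable
$n$-tuples of $m\times m$ matrices. This is the {\em principal component} of the
commuting variety. Let $\Omega_m$ be the closure of the orbit of
$\sum_{i=1}^m e_i\otimes e_i\otimes e_i$ under $\GL_m\times\GL_m\times\GL_m$.
The following relations are well known, cf.~\cite{Str,BL}.

\begin{lemma}\label{le:equiv}
If $\Sm^m(\C^n)$ has a point with $b$ branches, then so has $\Com(n,m)$. If
$\Com(m-1,m)$ has a point with $b$ branches, then so has $\Omega_m$.
\end{lemma}

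\begin{proof}
The commuting tuples together with a cyclic vector form a principal
$\GL_m$-bundle over $\Hilb^m(\C^n)$. Its part over $\Sm^m(\C^n)$ is open in
$\Com(n,m)\times\C^m$.

Write a tensor as a tuple of matrices $(T_1,\ldots,T_m)$. The points of the orbit
are the tuples $T_i=gD_ih$ with $g,h\in\GL_m$ and linearly independent diagonal
matrices $D_i$. Hence $T\mapsto(T_1,T_1^{-1}T_2,\ldots,T_1^{-1}T_m)$ identifies
$\Omega_m\cap\{\det T_1\ne0\}$ with $\GL_m\times\Com(m-1,m)$.
\end{proof}

\section{Stabilizers and the extension problem}

\subsection{Initial ideals}

Let $\Gamma\subset V$ be a set of $m\ge2$ points with vanishing ideal
$I(\Gamma)$. We write $R_j(\Gamma)\subseteq\C^\Gamma$ for the space of
restrictions of polynomials of degree at most~$j$. The {\em initial ideal}
$\ini(\Gamma)$ is spanned by the top degree forms of the elements of
$I(\Gamma)$. It is the limit of the sets $t\Gamma$ as $t\to0$, so it is a point
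of $\Sm^m(V)$. The algebra $\Oh(V)/\ini(\Gamma)$ is the graded algebra of the
filtration $R_j(\Gamma)$. In particular, $\ini(\Gamma)$ determines the
dimensions of these spaces.

Sets of the form $a\Gamma+v$ with $a\in\C^\times$ and $v\in V$ are called
{\em homothetic} to~$\Gamma$. They all have the same initial ideal.

\subsection{Rigidity}

A {\em field} on $\Gamma$ is a map $\delta\colon\Gamma\to V$. For $p\in\Oh(V)$,
let $dp(\delta)\in\C^\Gamma$ be the function whose value at $\gamma$ is the
derivative of $p$ at $\gamma$ in the direction $\delta(\gamma)$. We call
$\delta$ {\em trivial} if $\delta(\gamma)=a\gamma+v$ for some $a\in\C$ and
$v\in V$.

\begin{definition}
A field $\delta$ is {\em admissible in degree $j$} if
$dp(\delta)\in R_{j-1}(\Gamma)$ for all $p\in I(\Gamma)$ of degree at most~$j$.
The set $\Gamma$ is {\em rigid} if every field that is admissible in all degrees
is trivial. It is {\em $2$-rigid} if every field that is admissible in degree
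two is trivial.
\end{definition}

These notions are invariant under affine automorphisms of $V$. By Euler's
formula, trivial fields are admissible in all degrees.

\begin{proposition}\label{pr:isol}
If $\Gamma$ is rigid, then every set $\Gamma'$ of $m$ points that is
sufficiently close to $\Gamma$ and satisfies $\ini(\Gamma')=\ini(\Gamma)$ is
homothetic to~$\Gamma$.
\end{proposition}

\begin{proof}
Order the points, so that sets and fields are elements of $V^m$. Let $N$ be a
complement to the space of trivial fields. That space is the tangent space to
the homothety class of $\Gamma$. So every set near $\Gamma$ is homothetic to a
set $\Gamma+\eta$ with small $\eta\in N$.

If the claim fails, there are nonzero $\eta_i\in N$ with $\eta_i\to0$ and
$\ini(\Gamma+\eta_i)=\ini(\Gamma)$. We may assume that $\eta_i/\|\eta_i\|$
converges to a unit vector $\delta\in N$. Let $p\in I(\Gamma)$ have degree at
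most~$j$. Its part of degree $j$ lies in $\ini(\Gamma+\eta_i)$. So the vector of
values of $p$ on $\Gamma+\eta_i$ lies in $R_{j-1}(\Gamma+\eta_i)$. These
subspaces of $\C^m$ have the same dimension as $R_{j-1}(\Gamma)$ and therefore
converge to it. Dividing by $\|\eta_i\|$ and passing to the limit gives
$dp(\delta)\in R_{j-1}(\Gamma)$. Thus $\delta$ is admissible in all degrees and
not trivial, a contradiction.
\end{proof}

\subsection{Stabilizer and branches}

Normality enters through the following form of Zariski's connectedness theorem.

\begin{proposition}\label{pr:conn}
Let $\C^\times$ act on an irreducible normal affine variety $X$ and let $x$ be a
fixed point. Then $\{z\in X\mid z\ne x,\ \lim_{t\to0}tz=x\}$ is connected or
empty.
\end{proposition}

Put $J=\ini(\Gamma)$ and consider the groups
$$
 \stab(J):=\{g\in\GL(V)\mid gJ=J\},\qquad
 H_\Gamma:=\{g\in\GL(V)\mid g\Gamma\text{ is homothetic to }\Gamma\}.
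$$
Clearly $H_\Gamma\subseteq\stab(J)$. Let $\nu$ be the normalization map of
$\Sm^m(V)$. The action of $\GL(V)$ lifts to the normalization, and $\nu$ is an
isomorphism over the reduced subschemes. Since $\nu$ is finite, the limit
$y:=\lim_{t\to0}\nu^{-1}(t\Gamma)$ exists. It lies over~$J$.

\begin{theorem}\label{th:crit}
If $\Gamma$ is rigid, then the stabilizer of $y$ in $\GL(V)$ is $H_\Gamma$.
Hence $\Sm^m(V)$ has at least $[\stab(J):H_\Gamma]$ branches at~$J$.
\end{theorem}

This yields an analogue of the function of~\cite[\S7]{BI11}.

\begin{corollary}\label{co:ext}
Let $\Gamma$ be rigid and let $F\subseteq\stab(J)$ be a finite abelian group.
Let $\chi$ be a nontrivial character of $F$ that is trivial on $F\cap H_\Gamma$.
Then there is a semi-invariant rational function of weight $\chi$ on $\Sm^m(V)$
that is integral over the local ring at $J$ but does not belong to it.
\end{corollary}

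\begin{proof}
Let $X$ be an $F$-stable affine neighbourhood of $J$. By Theorem~\ref{th:crit}
there is $h\in\Oh(\nu^{-1}X)$ with $h(gy)=\chi(g)$ for all $g\in F$. The
function $f(z)=|F|^{-1}\sum_{g\in F}\chi(g)^{-1}h(gz)$ is integral over
$\Oh(X)$, and it satisfies $f(gz)=\chi(g)f(z)$ and $f(y)=1$. But $F$ fixes $J$,
so a function of weight $\chi$ that is regular at $J$ vanishes there.
\end{proof}

\section{Connected sums}

\subsection{Blocks}

\begin{definition}
A {\em block} is a finite $2$-rigid subset $\Delta$ of a vector space $U$ of
dimension at least two, such that $0\in\Delta$, the set
$\Delta^\circ:=\Delta\setminus\{0\}$ affinely spans $U$, and the barycenter of
$\Delta$ is not zero. Its {\em order} $k$ is the least degree of a polynomial
$q$ with $q(0)=0$ and $q=1$ on $\Delta^\circ$.
\end{definition}

We fix such a polynomial $q$ of degree $k$ and write $Q$ for its top degree
form. By the minimality of $k$ we have $Q\notin\ini(\Delta)$.

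Let $r\ge2$ and $V=V_1\oplus\cdots\oplus V_r$, where each $V_i$ is a copy
of~$U$. Let $\Gamma_i\subset V_i$ be the copy of $\Delta^\circ$. We call
$$
 \Gamma:=\Gamma_1\cup\cdots\cup\Gamma_r
$$
the {\em $r$-fold connected sum} of $\Delta$. Note that it does not contain the
origin. For $p\in\Oh(U)$, let $p_i\in\Oh(V)$ be the pullback under the
projection to $V_i$. The following polynomials vanish on $\Gamma$:
\begin{equation}\label{eq:gens}
 xx'\ \ (x\in V_i^*,\ x'\in V_j^*,\ i\ne j),\qquad
 p_i\ \ (p\in I(\Delta)),\qquad q_1+\cdots+q_r-1 .
\end{equation}

\subsection{Stabilizer and rigidity}

The group $\mu_k^r$ of $r$-tuples of $k$th roots of unity acts on $V$ by scaling
the summands.

\begin{proposition}\label{pr:stab}
The ideal $J=\ini(\Gamma)$ is generated by the top degree forms of the
polynomials~\eqref{eq:gens}. We have $\mu_k^r\subseteq\stab(J)$, while
$\mu_k^r\cap H_\Gamma$ is the diagonal subgroup~$\mu_k$.
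\end{proposition}

\begin{proof}
The top degree forms of the first two kinds generate an ideal of colength
$1+r(|\Delta|-1)$, which does not contain $Q_1+\cdots+Q_r$. So all the top
degree forms generate an ideal of colength at most $r(|\Delta|-1)=|\Gamma|$.
This ideal is contained in $J$ and hence equal to it. Each generator is
multiplied by a scalar under $\mu_k^r$, so $\mu_k^r\subseteq\stab(J)$.

Suppose that $\zeta\Gamma=a\Gamma+v$ with $\zeta\in\mu_k^r$. The projection to
$V_i$ maps $\Gamma$ onto $\Delta$, and $0$ is the only point with more than one
preimage. Hence the $i$th component of $v$ is zero and $\zeta_i\Delta=a\Delta$.
Comparing barycenters gives $\zeta_i=a$ for all~$i$.
\end{proof}

\begin{theorem}\label{th:sum}
Connected sums of a block are rigid.
\end{theorem}

Combining this with Theorem~\ref{th:crit} and Proposition~\ref{pr:stab}, we
obtain the following.

\begin{corollary}\label{co:branches}
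Let $\Delta\subset U$ be a block of order $k$ and let $\Gamma$ be its $r$-fold
connected sum. Then $\Sm^{r(|\Delta|-1)}(U^r)$ has at least $k^{r-1}$ branches
at $\ini(\Gamma)$.
\end{corollary}

\section{Orbits of abelian groups}\label{se:orbits}

We look for blocks with a transitive abelian group of symmetries. The
admissibility conditions then split according to the characters of that group.

Let $M$ be a finite abelian group, written additively, with character group
$M^\vee$. Let $S\ne M$ be a generating set with $0\in S$ and $|S|\ge3$, and put
$$
 \Delta_S:=\big\{(\chi(s)-1)_{s\in S\setminus\{0\}}\ \big|\ \chi\in M^\vee\big\}
 \subset\C^{|S|-1}.
$$
This set has $|M|$ points. The functions $e_w\colon\chi\mapsto\chi(w)$ for
$w\in M$ form a basis of $\C^{\Delta_S}$. The space $R_j(\Delta_S)$ is spanned by
the $e_w$ with $w$ in the $j$-fold sumset $jS=S+\cdots+S$.

For $u\in M$ we consider the following linear conditions on a function
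$f\colon S\to\C$:
\begin{equation}\label{eq:star}
 f(s)+f(s')=f(t)+f(t')\quad\text{whenever}\quad s+s'=t+t'\notin u+S .
\end{equation}

\begin{proposition}\label{pr:orbit}
Suppose that, for every $u\in M$, each solution of~\eqref{eq:star} is constant
on $S\setminus\{u\}$. Then $\Delta_S$ is a block, and its order is the least $k$
with $kS=M$.
\end{proposition}

\begin{proof}
The set $\Delta_S$ contains $0$ and has barycenter $(-1,\ldots,-1)$. It spans
$\C^{|S|-1}$, as the $e_s$ are linearly independent. The indicator function of
the origin is $|M|^{-1}\sum_we_w$, which gives the order~$k$. Since $S\ne M$ we
have $k\ge2$, so $\Delta_S^\circ$ lies in no affine hyperplane.

For $s\in S$ let $x_s$ be the affine function that restricts to $e_s$; thus
$x_0=1$. Let $\delta$ be admissible in degree two and write
$dx_s(\delta)=\sum_{u\in M}f_u(s)e_{s-u}$. Then $f_u(0)=0$ for all~$u$. If
$s+s'=t+t'$, the polynomial $p=x_sx_{s'}-x_tx_{t'}$ vanishes on $\Delta_S$, and
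$$
 dp(\delta)=\sum_u\big(f_u(s)+f_u(s')-f_u(t)-f_u(t')\big)\,e_{s+s'-u}.
$$
This function lies in $R_1(\Delta_S)$, so each $f_u$ solves~\eqref{eq:star}. For
$u\ne0$ it follows that $f_u$ vanishes on $S\setminus\{u\}$. Moreover, $f_0$ has
a constant value $a$ on $S\setminus\{0\}$. Therefore
$dx_s(\delta)=ae_s+f_s(s)$ for $s\ne0$, and $\delta$ is trivial.
\end{proof}

The hypothesis of Proposition~\ref{pr:orbit} does not change when $S$ is
translated. So it may be checked on a translate that does not contain~$0$.

\section{Two examples}\label{se:ex}

\subsection{Thirteen points in $\C^8$}

\begin{lemma}\label{le:13}
Let $M=\Z/13$ and $S=\{0,2,3,4,5,6,8,9,10\}$. Then $\Delta_S$ is a block of
order two.
\end{lemma}

\begin{proof}
We work with the translate $S'=S+2$, which is the complement of
$T=\{0,1,3,9\}$. Here are the pairs in $S'$, sorted by their sum~$c$:
$$
\begin{array}{r|l||r|l}
c&\text{pairs}&c&\text{pairs}\\ \hline
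0&(2,11),(5,8),(6,7)&7&(2,5),(8,12),(10,10)\\
1&(2,12),(4,10),(6,8),(7,7)&8&(2,6),(4,4),(10,11)\\
2&(4,11),(5,10),(7,8)&9&(2,7),(4,5),(10,12),(11,11)\\
3&(4,12),(5,11),(6,10),(8,8)&10&(2,8),(4,6),(5,5),(11,12)\\
4&(2,2),(5,12),(6,11),(7,10)&11&(4,7),(5,6),(12,12)\\
5&(6,12),(7,11),(8,10)&12&(2,10),(4,8),(5,7),(6,6)\\
6&(2,4),(7,12),(8,11)&&
\end{array}
$$
Every sum occurs, so $2S=M$. Write $f_s=f(s)$. Condition~\eqref{eq:star} says
that $f_s+f_{s'}$ is constant along row $c$ for each $c\in u+T$. Multiplication
by $3$ preserves $T$, so it suffices to treat $u=0,1,2,4,7$.

In each case we subtract a constant to make one value zero, and we call a second
value~$a$. The other values on $S'\setminus\{u\}$ then follow one at a time. The
row used is given in brackets.

\smallskip\noindent
{\em Case $u=0$.} From $f_7=0$, $f_8=a$ we get $f_6=-a$ [1], $f_{10}=3a$ [3],
$f_4=-3a$ [1], $f_{12}=5a$ [3], $f_2=-5a$ [1], $f_{11}=4a$ [9], $f_5=-2a$ [3].
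Row~9 also gives $f_{10}+f_{12}=f_2+f_7$.

\smallskip\noindent
{\em Case $u=1$.} From $f_7=0$, $f_2=a$ we get $f_{12}=-a$ [1], $f_{10}=2a$ [4],
$f_4=-2a$ [1], $f_5=3a$ [4], $f_8=5a$ [2], $f_6=-5a$ [1], $f_{11}=7a$ [4].
Row~10 gives $2f_5=f_4+f_6$.

\smallskip\noindent
{\em Case $u=2$.} From $f_8=0$, $f_{10}=a$ we get $f_6=-a$ [3], $f_{12}=2a$ [5],
$f_4=-2a$ [3], $f_5=5a$ [11], $f_7=6a$ [11], $f_{11}=-5a$ [3].
Row~2 gives $f_4+f_{11}=f_5+f_{10}$.

\smallskip\noindent
{\em Case $u=4$.} From $f_2=0$, $f_{10}=a$ we get $f_7=-a$ [4], $f_5=2a$ [7],
$f_{12}=-2a$ [4], $f_8=4a$ [7], $f_6=7a$ [5], $f_{11}=-7a$ [4].
Row~5 also gives $f_7+f_{11}=f_8+f_{10}$.

\smallskip\noindent
{\em Case $u=7$.} From $f_{10}=0$, $f_2=a$ we get $f_5=-a$ [7], $f_8=-3a$ [10],
$f_{12}=3a$ [7], $f_{11}=-5a$ [10], $f_6=-6a$ [8], $f_4=4a$ [10].
Row~8 also gives $2f_4=f_{10}+f_{11}$.

\smallskip
In every case the last equation reads $13a=0$. So $f$ is constant on
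$S'\setminus\{u\}$, and Proposition~\ref{pr:orbit} applies.
\end{proof}

\subsection{A Gorenstein example}

Let $\varphi(z)=z_1z_2+z_3z_4$ on $\F_2^4$, and let
$\beta(z,z')=\varphi(z+z')+\varphi(z)+\varphi(z')$ be the associated
nondegenerate alternating form.

\begin{lemma}\label{le:32}
Let $M=\F_2^4\times\F_2$ and $S=\{(z,\varphi(z))\mid z\in\F_2^4\}$. Then
$\Delta_S\subset\C^{15}$ is a block of order three. The initial ideal of its
twofold connected sum defines a Gorenstein algebra with Hilbert function
$(1,30,30,1)$.
\end{lemma}

\begin{proof}
Since $\beta$ is nondegenerate, we have $2S=M\setminus\{(0,1)\}$ and $3S=M$. We
check the hypothesis of Proposition~\ref{pr:orbit}. If $u\notin S$, then
$s+s=0\notin u+S$ for all $s\in S$, so \eqref{eq:star} forces $f$ to be
constant.

Now let $u=(z_0,\varphi(z_0))\in S$. We parametrize $S$ by
$s_z=(z+z_0,\varphi(z+z_0))$, so that $s_0=u$, and we put $g(z)=f(s_z)$. By
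expanding $\varphi$ we see that $s_z+s_{z'}\notin u+S$ if and only if
$\beta(z,z')=1$. Exactly one element of $M$ with a given first component lies
outside $u+S$. So \eqref{eq:star} says that, for $\beta(z,z')=1$, the sum
$g(z)+g(z')$ depends only on $z+z'$. Call $\{z,z',z+z'\}$ a triangle if
$\beta(z,z')=1$. It follows that $g$ has the same sum on any two triangles that
meet.

We may identify $\F_2^4$ with the even subsets of $\{1,\ldots,6\}$ modulo
complements, in such a way that $\beta$ is the parity of the intersection. The
nonzero vectors are then the edges of the complete graph on six vertices, and
the triangles are its triangles. So $g$ has the same sum $\Sigma$ on all of
them. For distinct vertices $a,b,c,d$ we get
$$
 0=\Sigma_{abc}+\Sigma_{abd}-\Sigma_{acd}-\Sigma_{bcd}=2g(ab)-2g(cd).
$$
Any two edges are either disjoint or both disjoint from a third. Hence $g$ is
constant away from $0$, and $\Delta_S$ is a block of order three.

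The graded algebra $B$ of $\Delta_S$ has Hilbert function $(1,15,15,1)$. Let
$\tau$ be the coefficient of $e_{(0,1)}$. For the nondegenerate form
$(h,h')\mapsto\tau(hh')$ on $\C^{\Delta_S}$ we have $R_0^\perp=R_2$ and
$R_1^\perp=R_1$. So the pairing $B_1\times B_2\to B_3$ is perfect. By
Proposition~\ref{pr:stab}, the graded algebra $A$ of the twofold connected sum
has $A_j=B_j\oplus B_j$ for $j=1,2$, and $A_3=(B_3\oplus B_3)/\C(Q,Q)$. The
pairing $A_1\times A_2\to A_3$ is an orthogonal sum of two perfect pairings.
Thus $A$ is Gorenstein.
\end{proof}

\section{Nonnormality}\label{se:nonnormal}

Corollary~\ref{co:branches}, applied to the blocks of Lemma~\ref{le:13} and
Lemma~\ref{le:32}, together with Lemma~\ref{le:inherit} proves our main result.

\begin{theorem}\label{th:main}
\begin{enumerate}
\item If $r\ge2$, $n\ge8r$ and $m\ge12r$, then $\Sm^m(\C^n)$ has a point with at
least $2^{r-1}$ branches. In particular, $\Sm^m(\C^n)$ is not normal for
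$n\ge16$ and $m\ge24$.
\item If $n\ge30$ and $m\ge62$, then $\Sm^m(\C^n)$ has a Gorenstein point with at
least three branches.
\end{enumerate}
\end{theorem}

The smallest example is explicit. Let $\omega=e^{2\pi i/13}$, and for
$1\le h\le12$ let $\gamma_h\in\C^8$ have the coordinates $\omega^{hs}-1$ with
$s\in\{2,3,4,5,6,8,9,10\}$. The two sets of 24 points
$$
 \{(\gamma_h,0),(0,\gamma_h)\}_h\qquad\text{and}\qquad
 \{(\gamma_h,0),(0,-\gamma_h)\}_h
$$
in $\C^{16}$ have the same initial ideal, with Hilbert function $(1,16,7)$. When
they are shrunk to the origin, they approach this ideal along different
branches.

With Lemma~\ref{le:equiv} we obtain the following.

\begin{corollary}
(1) The principal component $\Com(n,m)$ of the commuting variety is not normal
for $n\ge16$ and $m\ge24$.

(2) For $m\ge24$, the orbit closure $\Omega_m$ of the unit tensor has a point
with at least $2^{\lfloor m/12\rfloor-1}$ branches.
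\end{corollary}

Part~(2) does not follow from the argument in~\cite{BI11}. The function used
there is continuous on $\Omega_m$, so it cannot separate branches.

\begin{corollary}
Let $n\ge16$ and $m\ge24$, and let $\mathfrak a\subset\Oh((\C^n)^m)$ be the
ideal generated by the $S_m$-alternating polynomials. Then some power of
$\mathfrak a$ is not integrally closed.
\end{corollary}

\begin{proof}
By~\cite{ES}, $\Sm^m(\C^n)$ is the blow-up of $(\C^n)^m/S_m$ along the ideal
spanned by the products of two alternating polynomials. The Rees algebra of that
ideal is the ring of $S_m$-invariants of $\bigoplus_j\mathfrak a^{2j}$. If all
powers of $\mathfrak a$ were integrally closed, both rings would be normal, and
so would the blow-up.
\end{proof}

The Gorenstein example has a consequence for Waring rank.

\begin{corollary}\label{co:secant}
Let $n\ge30$, $m\ge62$ and $D\ge2m$. Then the variety of forms of degree $D$ in
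$n+1$ variables with border Waring rank at most $m$ is not normal. It has a
point with at least three branches.
\end{corollary}

The connected sum multiplies the dimension, so it seems unsuited to small $n$.
We leave the following open.

\begin{problem}
Find the least $n$ for which some $\Sm^m(\C^n)$ is not normal. By
Theorem~\ref{th:main} and~\cite{Fog}, it lies between $3$ and~$16$.
\end{problem}

\section{Remaining proofs}\label{se:proofs}

\subsection{Proof of Proposition~\ref{pr:conn}}

Write $\Oh(X)=R=\bigoplus_{d\in\Z}R_d$, where $f(tz)=t^df(z)$ for $f\in R_d$.
All $R_d$ with $d\ne0$ vanish at~$x$. Hence $\lim_{t\to0}tz=x$ if and only if
$R_{<0}$ vanishes at $z$ and the functions in $R_0$ take the same values at $z$
and~$x$. If also $z\ne x$, then $z$ lies in the open set $X'$ on which some
$f\in R_{>0}$ is nonzero. We may assume that $X'$ is not empty.

The variety $Y=\mathrm{Proj}\,R_{\ge0}$ is the geometric quotient of $X'$ by
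$\C^\times$, and $\pi\colon Y\to\mathrm{Spec}\,R_0$ is projective. So $\Oh(Y)$
is a finite $R_0$-module. Its elements are invariant rational functions on $X$
that are integral over~$R$. Since $X$ is normal, they extend to $X$, and thus
$\Oh(Y)=R_0$. By Zariski's connectedness theorem~\cite[Cor.~III.11.3]{Har}, the
fibres of $\pi$ are connected. As $\C^\times$ is connected, so are their
preimages in~$X'$.

Let $z\in X'$ have the same image in $\mathrm{Spec}\,R_0$ as $x$. Choose $a>0$
and $f\in R_a$ with $f(z)\ne0$. For $b>0$ and $h\in R_{-b}$, the invariant
$f^bh^a$ vanishes at $x$, hence at $z$. So $h(z)=0$. This shows that the set in
the proposition is the preimage of a fibre of~$\pi$. \qed

\subsection{Proof of Theorem~\ref{th:crit}}

The barycenter of a subscheme $Z$ is the point of $V$ at which each $x\in V^*$
takes the value $\frac1m\mathrm{tr}(x\mid\Oh(Z))$. Translation gives a
$\GL(V)$-equivariant isomorphism $\Sm^m(V)\simeq\Sm_0\times V$, where $\Sm_0$
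consists of the subschemes with barycenter~$0$. We may therefore replace
$\Sm^m(V)$ by $\Sm_0$ and assume that $\Gamma$ has barycenter~$0$. The sets in
$\Sm_0$ that are homothetic to $\Gamma$ are then the multiples $t\Gamma$. In
particular, $H_\Gamma$ fixes~$y$.

The standard monomials of $J$ for some term order form a basis of $\Oh(V)/J$.
The ideals modulo which they form a basis make up an affine open subset of
$\Hilb^m(V)$, see~\cite[\S18.4]{MS}. Let $X$ be its intersection with $\Sm_0$.
This is an affine neighbourhood of $J$ that is stable under scaling. Put
$$
 C:=\{Z\in X\mid Z\ne J,\ \textstyle\lim_{t\to0}tZ=J\}.
$$
For every $g\in\stab(J)$ we have $g\Gamma\in C$.

We claim that the orbit $\C^\times\Gamma$ is a connected component of $C$. The
map $t\mapsto t\Gamma$ extends to a nonconstant morphism $\C\to X$ with
$0\mapsto J$. As $X$ is affine, this morphism is finite. So the orbit is closed
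in~$C$. The points of $C$ near a point of the orbit are reduced, have
barycenter $0$, and have initial ideal~$J$. By Proposition~\ref{pr:isol} they
lie in the orbit. So the orbit is also open in $C$ for the classical topology,
which proves the claim.

Now suppose that $gy=y$. Then $g\in\stab(J)$. The point $y$ is fixed by
$\C^\times$, and both $\nu^{-1}(\Gamma)$ and $\nu^{-1}(g\Gamma)$ tend to $y$
under scaling. By Proposition~\ref{pr:conn}, applied to $\nu^{-1}(X)$, they lie
in a connected set of points that tend to $y$ and are different from~$y$. These
points are not fixed by $\C^\times$, so none of them lies in the finite set
$\nu^{-1}(J)$. Hence $\nu$ maps this connected set into~$C$. The claim gives
$g\Gamma\in\C^\times\Gamma$, that is, $g\in H_\Gamma$.

Finally, the $\stab(J)$-orbit of $y$ is contained in $\nu^{-1}(J)$, which gives
the bound on the number of branches. \qed

\subsection{Proof of Theorem~\ref{th:sum}}

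We first prove a property of blocks.

\begin{lemma}\label{le:mult}
Let $\Delta\subset U$ be a block and let $\phi\colon\Delta^\circ\to\C$. If
$x\phi$ is the restriction of an affine function for every $x\in U^*$, then
$\phi$ is constant.
\end{lemma}

\begin{proof}
Since $\Delta^\circ$ affinely spans $U$, the affine function $\ell_x$ that
restricts to $x\phi$ is unique and depends linearly on~$x$. Define $v\in U$ by
$x(v)=-\ell_x(0)$ for all $x\in U^*$. Consider the field on $\Delta$ given by
$\delta(0)=v$ and $\delta(\gamma)=\phi(\gamma)\gamma$ for
$\gamma\in\Delta^\circ$.

A polynomial $p\in I(\Delta)$ of degree at most two has the form $P+x$ with a
quadratic form $P$ and $x\in U^*$. On $\Delta^\circ$ we have $P=-x$ and thus
$dp(\delta)=\phi\,(2P+x)=-\ell_x$. At the origin we have
$dp(\delta)=x(v)=-\ell_x(0)$. So $\delta$ is admissible in degree two, and hence
trivial. This means that $(\phi(\gamma)-a)\gamma=v$ on $\Delta^\circ$ for some
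$a\in\C$. As $\Delta^\circ$ does not lie on a line, we get $v=0$ and $\phi=a$.
\end{proof}

Now let $\delta$ be a field on the connected sum $\Gamma$ that is admissible in
all degrees, and let $\delta^j\colon\Gamma\to V_j$ be its components. We use the
three kinds of polynomials in~\eqref{eq:gens} in turn.

\smallskip
1. Let $x\in V_i^*$ and $x'\in V_j^*$ with $i\ne j$. The function
$d(xx')(\delta)$ is affine on $\Gamma$, and on $\Gamma_i$ it equals
$x\cdot x'(\delta^j)$. By Lemma~\ref{le:mult}, $x'(\delta^j)$ is constant on
$\Gamma_i$. As $x'$ is arbitrary, $\delta^j$ has a constant value
$v_{ij}\in V_j$ on $\Gamma_i$.

\smallskip
2. Fix $i\ne j$ and let $p\in I(\Delta)$ have degree at most two. Then
$dp_j(\delta)$ is the restriction of an affine function $\ell$ on~$V$. On
$\Gamma_i$ it is constant, and its value is the derivative of $p$ at $0$ in the
direction $v_{ij}$. Since $\Gamma_i$ affinely spans $V_i$, this value is
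$\ell(0)$.

Consider the field on $\Delta=\Gamma_j\cup\{0\}$ that equals $\delta^j$ on
$\Gamma_j$ and $v_{ij}$ at the origin. We have just seen that it is admissible in
degree two. So it is trivial, which gives
$$
 \delta^j(\gamma)=a_j\gamma+v_{ij}\qquad\text{for all }\gamma\in\Gamma_j
$$
with some $a_j\in\C$. This equation determines $a_j$ and $v_{ij}$, so
$v_j:=v_{ij}$ does not depend on~$i$. We subtract the constant field
$v_1+\cdots+v_r$ from $\delta$. We then have $\delta(\gamma)=a_j\gamma$ for all
$j$ and all $\gamma\in\Gamma_j$.

\smallskip
3. Let $p=q_1+\cdots+q_r-1$, which has degree $k$. By Euler's formula,
$dp(\delta)$ is congruent to $k\sum_ja_jq_j$ modulo $R_{k-1}(\Gamma)$.
Admissibility in degree $k$ thus yields a polynomial $h$ of degree less than $k$
that equals $a_j$ on $\Gamma_j$ for every~$j$. Suppose that $a_j\ne h(0)$ for
some~$j$. Then the restriction of $(h-h(0))/(a_j-h(0))$ to $V_j$ vanishes at the
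origin and equals $1$ on $\Gamma_j$. This contradicts the minimality of~$k$.
Therefore all $a_j$ are equal, and $\delta$ is trivial. \qed

\subsection{Proof of Corollary~\ref{co:secant}}

We compare the secant variety with the Hilbert scheme, following~\cite{BB,BK}.
Let $W=\C^{n+1}$. Let $\sigma\subset\Sym^DW$ be the closure of the set of sums of
$m$ powers $w^D$, and let $\Sm$ be the smoothable component of
$\Hilb^m(\mathbb PW)$. It contains $\Sm^m(\C^n)$ as an open subset.

We use two standard facts~\cite{Got}. A subscheme $Z\subset\mathbb PW$ of length
$m$ imposes independent conditions on the forms of each degree $j\ge m-1$.
Moreover, $Z\mapsto I(Z)_m$ is a closed embedding of the Hilbert scheme into a
Grassmannian $\mathrm{Gr}$. Hence
$$
 E:=\{(Z,f)\mid Z\in\Sm,\ f\in I(Z)_D^\perp\}
$$
is a vector bundle of rank $m$ over $\Sm$, and it is closed in
$\mathrm{Gr}\times\Sym^DW$. It is irreducible, and its projection to $\Sym^DW$
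has dense image in~$\sigma$.

For $f\in\Sym^DW$ consider the pairing $(a,b)\mapsto\langle f,ab\rangle$ on
$\Sym^mW^*\times\Sym^{D-m}W^*$. Let $(Z,f)\in E$. After trivializing $\Oh_Z(1)$,
the pairing factors through the surjection onto $\Oh(Z)\times\Oh(Z)$. So its rank
is at most $m$, and if the rank is $m$, then its left kernel is $I(Z)_m$. If $Z$
is Gorenstein, then the rank is $m$ for general $f\in I(Z)_D^\perp$.

Let $E^\circ\subset E$ and $\sigma^\circ\subset\sigma$ be the open sets on which
the rank is~$m$. Sending $f$ to the pair consisting of the left kernel and $f$
defines a morphism $\sigma^\circ\to\mathrm{Gr}\times\Sym^DW$. It maps a dense
subset into $E$, and hence all of $\sigma^\circ$ into $E^\circ$. It is inverse to
the projection $E^\circ\to\sigma^\circ$. We thus have a smooth morphism
$\sigma^\circ\simeq E^\circ\to\Sm$ whose image contains all Gorenstein points.
The assertion follows from Theorem~\ref{th:main}(2). \qed

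\begin{thebibliography}{99}

\bibitem{AAM} H.~Ananthnarayan, L.~L. Avramov, and W.~F. Moore,
\emph{Connected sums of Gorenstein local rings},
J. Reine Angew. Math. 667 (2012).

\bibitem{BL} M.~Bl\"aser and V.~Lysikov,
\emph{On degeneration of tensors and algebras}, Proc. MFCS 2016.

\bibitem{BB} W.~Buczy\'nska and J.~Buczy\'nski,
\emph{Secant varieties to high degree Veronese reembeddings, catalecticant
matrices and smoothable Gorenstein schemes}, J. Algebraic Geom. 23 (2014).

\bibitem{BK} J.~Buczy\'nski and H.~Keneshlou,
\emph{Cactus scheme, catalecticant minors and singularities of secant varieties
to high degree Veronese reembeddings}, preprint, 2024.

\bibitem{BI11} P.~B\"urgisser and C.~Ikenmeyer,
\emph{Geometric complexity theory and tensor rank}, Proc. STOC 2011;
arXiv:1011.1350.

\bibitem{BI17} P.~B\"urgisser and C.~Ikenmeyer,
\emph{Fundamental invariants of orbit closures}, J. Algebra 477 (2017).

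\bibitem{CEVV} D.~Cartwright, D.~Erman, M.~Velasco, and B.~Viray,
\emph{Hilbert schemes of 8 points}, Algebra Number Theory 3 (2009).

\bibitem{CMT} A.~Craw, D.~Maclagan, and R.~R. Thomas,
\emph{Moduli of McKay quiver representations II: Gr\"obner basis techniques},
J. Algebra 316 (2007).

\bibitem{ES} T.~Ekedahl and R.~Skjelnes,
\emph{Recovering the good component of the Hilbert scheme},
Ann. of Math. 179 (2014).

\bibitem{Fog} J.~Fogarty,
\emph{Algebraic families on an algebraic surface}, Amer. J. Math. 90 (1968).

\bibitem{Got} G.~Gotzmann,
\emph{Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines
graduierten Ringes}, Math. Z. 158 (1978).

\bibitem{Hai} M.~Haiman,
\emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture},
J. Amer. Math. Soc. 14 (2001).

\bibitem{Har} R.~Hartshorne, \emph{Algebraic Geometry}, Springer, 1977.

\bibitem{Iar} A.~Iarrobino,
\emph{Reducibility of the families of 0-dimensional schemes on a variety},
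Invent. Math. 15 (1972).

\bibitem{Jel20} J.~Jelisiejew,
\emph{Pathologies on the Hilbert scheme of points}, Invent. Math. 220 (2020).

\bibitem{Jel23} J.~Jelisiejew,
\emph{Open problems in deformations of Artinian algebras, Hilbert schemes and
around}, preprint, 2023.

\bibitem{Kum} S.~Kumar,
\emph{Geometry of orbits of permanents and determinants},
Comment. Math. Helv. 88 (2013).

\bibitem{Lee} K.~Lee,
\emph{The singularities of the principal component of the Hilbert scheme of
points}, preprint, 2008.

\bibitem{MS} E.~Miller and B.~Sturmfels,
\emph{Combinatorial Commutative Algebra}, Springer, 2005.

\bibitem{Pin} H.~Pinkham,
\emph{Deformations of algebraic varieties with $G_m$ action},
Ast\'erisque 20 (1974).

\bibitem{Str} V.~Strassen,
\emph{Rank and optimal computation of generic tensors},
Linear Algebra Appl. 52/53 (1983).

\end{thebibliography}

\end{document}
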